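\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\dv}{\,d\mathrm{vol}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}
\title{On the topology of the base of an Einstein metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

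\begin{abstract}
He, Petersen and Wylie studied Einstein warped products through an equation on the base. We determine which closed manifolds occur as bases when the fiber is allowed to be a homogeneous space whose shape varies from point to point. We prove that a closed manifold $M$ has finite fundamental group if and only if $M\times F$ carries an Einstein metric of positive scalar curvature for some product $F$ of spheres and Stiefel manifolds. The factor $F$ can be taken arbitrarily highly connected. We also show that every metric of positive Ricci curvature on a closed manifold is a limit of orbit spaces of compact Einstein manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Following He, Petersen and Wylie \cite{HPW}, a closed Riemannian manifold $(M^n,g)$ with a function $f$ is called $(\lambda,n+m)$-Einstein if
\[
\Ric_f^m:=\Ric+\Hess f-\tfrac1m\,df\otimes df=\lambda g .
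\]
For an integer $m>1$ this says that $M$ is the base of an Einstein warped product with warping function $w=e^{-f/m}$. A compact non-trivial solution has $\lambda>0$, by \cite{KK} in the closed case and by \cite{HPW} when there is a boundary. Its fundamental group is therefore finite.

One would like to know whether the Einstein condition restricts the topology of the base any further. This is close to a question of Besse \cite{Besse}, who asks whether every closed manifold of dimension at least five is Einstein. We settle the stable form of the question for positive Einstein constant. All manifolds are smooth and connected.

\begin{theorem}\label{main}
A closed manifold $M$ has finite fundamental group if and only if there is a closed manifold $F$ such that $M\times F$ admits an Einstein metric of positive scalar curvature. For any given $k$, one can take $F$ to be a $k$-connected product of spheres and real Stiefel manifolds.
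\end{theorem}

One implication is Myers' theorem. The other applies, for example, to the K3 surface, to four-manifolds violating the Hitchin--Thorpe inequality, and to all exotic spheres. Applied to the double of a regular neighborhood of high codimension, it gives the following.

\begin{corollary}
Let $Z$ be a finite connected complex with finite fundamental group and let $k\geq1$. Then $Z$ is a retract of a closed Einstein manifold $E$ of positive scalar curvature, and the inclusion $Z\to E$ is $k$-connected.
\end{corollary}

The main part of the paper proves a statement about the geometry of the base.

\begin{theorem}\label{geom}
Let $(M,g)$ be closed with $\Ric>0$, and let $k\geq1$. There are a $k$-connected product $F$ of spheres and real Stiefel manifolds, a compact Lie group $K$ acting transitively on $F$, and a $K$-invariant Einstein metric of positive scalar curvature on $M\times F$. The quotient metric on $M$ can be taken arbitrarily $C^2$-close to $g$.
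\end{theorem}

Theorem \ref{main} follows by applying this to $M\times\Sph^l$, which has a metric with $\Ric>0$ for large $l$ by Proposition \ref{stable}.

\begin{remark}
The product of a $\lambda$-Einstein manifold with a $(\lambda,n+m)$-Einstein manifold solves the latter equation. Take for the second factor the compact interval in \cite[Section 3]{HPW}, or a closed example from \cite{LPP}. It follows that for every $m\geq2$, a closed manifold is a factor of a compact non-trivial $(\lambda,n+m)$-Einstein manifold exactly when its fundamental group is finite.
\end{remark}

\begin{remark}
The known constructions of positive Einstein metrics start from a special base. It is K\"ahler--Einstein for the bundles of \cite{WZ,LPP} and the Sasakian metrics of \cite{BGK}. It is an interval in \cite{Bohm} and in the recent work \cite{NW,Wang,Siffert}. The new metrics of \cite{Ozuch,CS} live on particular four-manifolds. We know of no earlier existence theorem in which the base is an arbitrary simply connected manifold. On the other hand, our fiber depends on $M$ and we give no bound for its dimension. Besse's question for $M$ itself is not answered here.
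\end{remark}

A varying fiber metric acts on the base like a scalar field with a potential. If the potential could be chosen freely, Nash's embedding theorem would solve the equations. We show that enough potentials can be imitated by large collections of eigenfunctions. We then show that an eigenfunction can be traded for a Stiefel manifold together with an eigenfunction of half the eigenvalue. At eigenvalue $2\lambda$ the Stiefel manifold alone suffices, and the process ends.

\begin{remark}
Several ingredients have precedents. Nash's theorem is used to design potentials for ordinary differential equations in \cite{Tao}. Sums of eigenfunctions approximate metrics in \cite{BBG}, and high frequency fields imitate matter in general relativity \cite{HL}. Lemma \ref{rigid} is in the spirit of semiclassical inverse spectral theory \cite{GU}. Our Stiefel manifolds are modeled on the Einstein metrics of Jensen \cite{Jensen}. The appendix develops the surgery of Sha and Yang \cite{SY}. Its conclusion was obtained for simply connected spin five-manifolds in \cite{RT}, and for homotopy spheres of dimension at least seven it follows from \cite{Li}.
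\end{remark}

In section 2 we set up the variational problem. In section 3 we solve it with a well chosen potential, and in section 4 we replace the potential by eigenfunctions. In section 5 we make all the eigenvalues equal. Section 6 contains the halving construction and the proof of Theorem \ref{geom}. Proposition \ref{stable} is proved in the appendix.

\section{Einstein metrics and scalar fields}

In this section we introduce the functional and record how its critical points behave under perturbation.

Let a compact Lie group $K$ act on a closed manifold $X$, and let $R$ be an orthogonal representation of $K$. Consider an invariant metric $g$, an invariant function $f$ with $\int e^{-f}\dv=1$, and an equivariant map $\phi:X\to R$. Set
\begin{equation}\label{S}
\cS(g,f,\phi)=\int_X\big(\scal+|\nabla f|^2+2\lambda f-|d\phi|^2+\theta|\phi|^2\big)e^{-f}\dv .
\end{equation}
This is Perelman's functional \cite{Perelman} coupled to scalar fields. We call $\theta$ the \emph{mass}. The gradient at an invariant configuration is invariant, so critical points satisfy
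\[
\Ric+\Hess f=\lambda g+\sum_i d\phi_i\otimes d\phi_i,\qquad -\Delta_f\phi=\theta\phi,
\]
where $\Delta_f=\Delta-\nabla f\cdot\nabla$. If $R=0$, the variation of $f$ gives in addition
\begin{equation}\label{feq}
\Delta_ff+2\lambda f=\text{const}.
\end{equation}

Let $G/H$ be a compact homogeneous space. A $G$-invariant metric on $X\times G/H$ consists of a metric $g$ on $X$, a family $h$ of invariant metrics on $G/H$, and a connection. The connection takes values in the invariant vector fields of $G/H$. Write $D$ for its covariant derivative and $\Omega$ for its curvature, and write the weight upstairs as $f+\log\mathrm{vol}(h)$. By O'Neill's formula \cite[9.37]{Besse} and an integration by parts, the first three terms of \eqref{S} upstairs equal, up to a constant,
\begin{equation}\label{KK}
\int_X\Big(\scal_g+|\nabla f|^2+2\lambda f+\scal(h)+\lambda\log\det h-\tfrac14|Dh|_h^2-\tfrac14|\Omega|_h^2\Big)e^{-f}\dv .
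\end{equation}

All our functionals are of this kind, with extra potential terms and finitely many real variables. Integral constraints are handled by Lagrange multipliers, which we count among the variables. Invariant vector fields and infinitesimal gauge transformations act on a configuration $z$ through a first order operator $\cL_z$ with injective symbol. We call the variations in its image \emph{trivial}.

At a critical point, the kernel of the principal symbol of the Hessian $L$ is the image of the symbol of $\cL_z$. For scalar fields and connections this is clear. For $(g,f)$, the equations prescribe $\Delta f$ and $\Ric+\Hess f$ modulo lower order terms, so the claim reduces to the corresponding fact for the linearized Ricci tensor. Hence $L+\cL_z\cL_z^*$ is self-adjoint and elliptic.

It follows that the kernel of $L$ modulo trivial variations is a finite dimensional space $\mathcal N$ of smooth variations. A linear functional with smooth density that kills trivial variations is in the range of $L$ if and only if it vanishes on $\mathcal N$. We call $z$ \emph{nondegenerate} if $\cL_z$ is injective and $\mathcal N=0$.

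\begin{lemma}\label{persist}
Let $z_0$ be a nondegenerate critical point of $\cS_0$. Let $\cS_i$ be functionals whose integrands and operators $\cL$ converge smoothly to those of $\cS_0$. Then for large $i$ there are nondegenerate critical points $z_i$ of $\cS_i$, and $z_i\to z_0$ smoothly.
\end{lemma}

\begin{proof}
Fix an invariant $L^2$ product, let $\cL_0$ be the operator of $\cS_0$ at $z_0$, and consider
\begin{equation}\label{gauge}
\nabla\cS_i(z)+\cL_0\cL_0^*(z-z_0)=0 .
\end{equation}
For $i=0$ the linearization at $z_0$ is invertible from $C^{2,\alpha}$ to $C^\alpha$. The implicit function theorem and elliptic regularity give solutions $z_i\to z_0$.

Put $\xi=\cL_0^*(z_i-z_0)$ and pair \eqref{gauge} with $\cL_{z_i}\xi$. Invariance of $\cS_i$ gives $\langle\cL_0\xi,\cL_{z_i}\xi\rangle=0$. We also have $\|\cL_0\xi\|\geq c\|\xi\|_{H^1}$ and $\|(\cL_{z_i}-\cL_0)\xi\|=o(\|\xi\|_{H^1})$. Hence $\xi=0$ and $z_i$ is critical.

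The same estimate shows that $\cL_0^*\cL_{z_i}$ is invertible. So a null vector of the Hessian at $z_i$ differs by a trivial variation from one killed by $\cL_0^*$. The latter is zero, because the linearization of \eqref{gauge} at $z_i$ is invertible.
\end{proof}

\begin{lemma}\label{pencil}
Let $Q\geq0$ be an $L^2$-bounded quadratic form that kills trivial variations and is positive definite on $\mathcal N$. Then $L+sQ$ has only trivial null vectors for small $s\neq0$. If $Q$ has finite rank, this holds for all but finitely many $s$.
\end{lemma}

\begin{proof}
Eliminating a complement of $\mathcal N$ leaves the form $sQ|_{\mathcal N}+O(s^2)$. If $Q$ has finite rank, degeneracy is the vanishing of a polynomial in $s$, and we have just seen that this polynomial is not zero.
\end{proof}

\section{Solutions with a prescribed potential}

From here through section 6, $(M^n,g_0)$ has $\Ric>0$ and is scaled to have unit volume. In this section and the next, $\lambda=0$.

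Fix $q$ with $2q\geq k$. Let $U(q+1)$, extended by complex conjugation, act on $\Sph^{2q+1}$. The isotropy group fixes no tangent vector. The invariant metrics are the Berger metrics, obtained from the unit metric by dividing the Hopf direction by $y_1$ and its complement by $y_2$. Their scalar curvature is $W=4q(q+1)y_2-2qy_2^2/y_1$. With $s=y_2/y_1$, both partial derivatives of $W$ are positive when $s\leq1$, and
\begin{equation}\label{concave}
dW(y)\cdot y'=W(y')+2q\,y_1'(s-s')^2 .
\end{equation}

Let $B$ be a product of $d/2$ such spheres and $K_B$ the product of the groups. The invariant metrics on $B$ are parametrized by $y\in\R^d_+$, the open positive orthant. We write $W(y)$ for their scalar curvature. By \eqref{KK}, the functional of $M\times B$ is
\[
\cW(g,f,y)=\int_M\big(\scal+|\nabla f|^2-|dy|_\gamma^2+W(y)\big)e^{-f}\dv ,
\]
where $\gamma$ is a metric on $\R^d_+$ with constant coefficients in the coordinates $\log y_i$.

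A map from $M$ to $\R^d$ is \emph{free} if its first and second partial derivatives are linearly independent at each point. A \emph{supporting family} for $y:M\to\R^d_+$ is a smooth map $N:M\to\R_+^d$ such that the function $N(x)\cdot y$ attains its minimum only at $x$, and does so nondegenerately. We call $y$ \emph{convex} if it is a free embedding with a supporting family. This is a $C^2$-open condition: for a nearby map, project $N(x)$ to the conormal space at $x$.

\begin{lemma}\label{nash}
Let $\bar g$ be a metric on $M$. For a suitable $d$ there is a convex map $y$ such that
\begin{enumerate}
\item $y^*\gamma=\bar g$, and $\log y$ is free;
\item the functions $W\circ y$, $\sum y_i$ and $y_1$ are constant;
\item $\ell=dW\circ y$ is a supporting family.
\end{enumerate}
\end{lemma}

\begin{proof}
On one sphere, $W/(y_1+y_2)$ is a non-constant function of $s$. Take two spheres with ratios $s,s'\in(0,1)$ at which its values differ. Fix $s'$ and vary $s$. We can adjust the two scales so that $W$ and $\sum y_i$ stay constant. This gives an arc $\Gamma\subset\R^4_+$, which we parametrize by $\gamma$-arclength.

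A product of copies of $\Gamma$ is a Euclidean cube of fixed side length. By Nash's theorem \cite{Nash,GR}, $(M,\bar g)$ has a free isometric embedding $(r_1,r_2,\dots)$ into such a cube, and we may add a constant first coordinate. Put $y=(\Gamma(r_1),\Gamma(r_2),\dots)$. Then (2) holds, and (3) follows from \eqref{concave}.

Suppose an operator $D=b^{ij}\partial_i\partial_j+b^i\partial_i$ kills $y$ at a point. Then $\Gamma'\,Dr_l+\Gamma''\,b(dr_l,dr_l)=0$ for all $l$. By \eqref{concave}, $dW\cdot\Gamma'=0<dW\cdot\Gamma''$. So all $Dr_l$ vanish, and $D=0$. For $\log y$ we argue in the same way, using that $(\log\Gamma)''$ is orthogonal to $(\log\Gamma)'$.
\end{proof}

Next we describe the potentials that eigenfunctions will be able to imitate. For a function $C$ on $[0,\infty)$ put
\[
(IC)(s)=\int_{\R^n}C(|\xi|^2+s)\,d\xi .
\]
Call $C$ \emph{admissible} if it is non-increasing and is a polynomial in $e^{-s}$ without constant term. Let $\cC$ be the cone of finite sums of functions $(IC)(A\cdot y)$, with $C$ admissible and $A\in\R^d_+$. Given a bounded open set $O$ with closure in $\R^d_+$, let $\bar\cC$ be the closure of $\cC$ in $C^\infty(\bar O)$. It contains all positive superpositions of the functions $e^{-A\cdot y}$ over compact sets of $A$.

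\begin{lemma}\label{interior}
Let $H=\{\sum y_i=b\}$. There are $P_*\in\bar\cC$ and an integer $r$ with the following property. If $V\in C_c^\infty(O)$ and $\|V\|_{C^r}\leq1$, then $P_*+V$ agrees to second order along $H$ with an element of $\bar\cC$.
\end{lemma}

\begin{proof}
We have $I^2=\pi^n(-d/ds)^{-n}$. Let $\varphi$ be smooth on $[0,\infty)$, supported in a fixed interval, and small in $C^{n+1}$. Then $e^{-s}+\varphi=IC$, where
\[
-C'=\pi^{-n/2}e^{-s}+\pi^{-n}(-d/ds)^{n+1}I\varphi=e^{-s}G(e^{-s})
\]
and $G$ is smooth and positive on $[0,1]$. Approximating $G$ by positive polynomials, we see that $(e^{-s}+\varphi)(A\cdot y)$ lies in $\bar\cC$.

Fourier inversion in polar coordinates gives $V(y)=\int_{\Sph^{d-1}}\varphi_\omega(\omega\cdot y)\,d\omega$. Here $\|\varphi_\omega\|_{C^{n+1}}\leq C\|V\|_{C^r}$ for $r=n+d+2$. Let $\mathbf 1=(1,\dots,1)$ and $(a_2,a_3,a_4)=(6,-8,3)$, so that $\sum a_t=1$ and $\sum ta_t=\sum t^2a_t=0$. Then $\varphi_\omega(\omega\cdot y)$ agrees to second order along $H$ with
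\[
\sum_{t=2}^4a_t\,\varphi_\omega\big((\omega+t\mathbf 1)\cdot y-tb\big).
\]
The vectors $\omega+t\mathbf 1$ lie in $\R^d_+$, and their products with $y\in O$ lie in a fixed interval, outside which we may cut off. So we can take for $P_*$ a large multiple of $\sum_t\int e^{-(\omega+t\mathbf 1)\cdot y}d\omega$.
\end{proof}

\begin{proposition}\label{classical}
There is a $P\in\cC$ for which
\[
\cS_P=\cW+\int_MP(y)\dv
\]
has a nondegenerate critical point $(g,f,y)$ with $y$ convex and $g$ as close to $g_0$ as we like.
\end{proposition}

\begin{proof}
Rescaling $y$ preserves $\gamma$, $\cC$ and convexity, and multiplies $W$ by a constant. So we may replace $W$ by $\beta W$ for any $\beta>0$. Let $T$ be the weighted tension field of $y$, regarded as a covector on $\R^d_+$ by means of $\gamma$. The Euler--Lagrange equations are
\begin{gather}
\Ric+\Hess f=y^*\gamma+\tfrac12e^fP(y)\,g,\notag\\
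\scal+2\Delta f-|\nabla f|^2-|dy|^2_\gamma+\beta W(y)=\text{const},\notag\\
2T+\beta\,dW+e^f\,dP=0.\label{yeq}
\end{gather}
Take $g=g_0$ and $f=0$. Choose $\varpi>0$ with $\bar g=\Ric-\frac\varpi2g>0$, and let $y$ be given by Lemma \ref{nash}. Let $O$ be a neighborhood of $\Sigma=y(M)$. The three equations hold provided that
\begin{equation}\label{jet}
P=\varpi,\qquad dP=-\beta\ell-2T\qquad\text{along }\Sigma .
\end{equation}
The covector $\ell$ is conormal to $\Sigma$. So is $T$, because $y^*T=\mathrm{div}(\bar g-\frac12(\mathrm{tr}_g\bar g)g)$, which vanishes by the Bianchi identity.

Given a supporting family $N$ and a positive function $a$ on $M$, put
\[
P_\tau(y)=\tau^{n/2}\int_M a(x)J(x)\,e^{-\tau N(x)\cdot(y-y(x))}\dv(x)\in\bar\cC .
\]
For a suitable positive $J$ depending only on $N$, Laplace's method shows that along $\Sigma$
\begin{equation}\label{laplace}
P_\tau\to a,\qquad \tau^{-1}dP_\tau\to-aN\qquad\text{in }C^\infty\text{ as }\tau\to\infty .
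\end{equation}

Choose $\varepsilon>0$ with $a=\varpi-\varepsilon P_*>0$ on $\Sigma$, and apply \eqref{laplace} with $N=\ell$. This gives $P_1\in\bar\cC$ and $V_1\in C_c^\infty(O)$ with $\|V_1\|_{C^r}<\varepsilon/3$, such that $P'=\varepsilon P_*+P_1+V_1$ equals $\varpi$ on $\Sigma$.

The family $N=\beta\ell+2T+dP'$ is conormal. For large $\beta$ it is supporting, since $N/\beta$ is close to $\ell$. Fix such a $\beta$. Now use $\tau^{-1}P_\tau$ for this $N$, with $a=1$. We obtain $P_2\in\bar\cC$ and $V_2$ with $\|V_2\|_{C^r}<\varepsilon/3$, such that $P_2+V_2$ vanishes on $\Sigma$ and has differential $-N$ there. Then $P=P'+P_2+V_2$ satisfies \eqref{jet}.

To achieve nondegeneracy, let $V_3\in C_c^\infty(O)$ equal $\mathrm{dist}(\cdot,\Sigma)^2$ near $\Sigma$. Adding $sV_3$ to $P$ preserves \eqref{jet}. It adds $sQ$ to the Hessian, where $Q=2\int|\dot y^\perp|^2$.

Suppose a null vector of the Hessian has $\dot y^\perp=0$. After subtracting a trivial variation we have $\dot y=0$. Linearize \eqref{yeq}. Since $y_1$ is constant, the first component reads $\dot f\,\partial_1P=0$. As $\partial_1P=-\beta\,\partial_1W\neq0$, we get $\dot f=0$. The remaining components say that $\langle\dot g,\Hess\log y\rangle$ is a combination of first derivatives of $\log y$. Hence $\dot g=0$ by freeness. The operator $\cL$ is injective because $y$ is an embedding. By Lemma \ref{pencil}, the critical point is nondegenerate for small $s\ne0$.

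Only the $2$-jet of $P+sV_3$ along $\Sigma$ matters here. By Lemma \ref{interior} this is the $2$-jet of an element of $\bar\cC$ when $s$ is small. Approximate that element by one in $\cC$ and apply Lemma \ref{persist}.
\end{proof}

\section{From potentials to eigenfunctions}

In this section we replace the potential $P$ by finitely many eigenfunctions on $M\times B$.

For $a>b\geq0$, consider the real parts of the spherical harmonics of bidegree $(a,b)$ on $\Sph^{2q+1}$. They form an absolutely irreducible representation of our group, in which the isotropy group fixes exactly one line. They have eigenvalue $(a-b)^2y_1+(4ab+2q(a+b))y_2$ for the Berger metric.

Taking tensor products, we get a set $\cA\subset\R^d_+$. Each $A\in\cA$ comes with a representation $R_A$ of $K_B$ and an equivariant map $Y_A:B\to R_A$ with $|Y_A|=1$ and $|dY_A|^2=A\cdot y$. The equivariant maps $M\times B\to R_A$ are the maps $\psi Y_A$ with $\psi\in C^\infty(M)$. The weighted Laplacian acts on $\psi$ by
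\[
H_A=-\Delta_f+A\cdot y .
\]
For every $A\in\R_+^d$ and all large $\tau$, the set $\cA$ contains an element $\tau^2A+O(\tau)$.

Write $z=(g,f,y)$, and let $E_A(z)$ be the lowest eigenvalue of $H_A$. It is simple. A simple eigenvalue $\mu$ with normalized eigenfunction $\psi$ varies according to
\begin{equation}\label{mudot}
\dot\mu=\int_M\Big(-\dot g(\nabla\psi,\nabla\psi)+(A\cdot\dot y)\psi^2+\dot\varrho\,\big(|\nabla\psi|^2+(A\cdot y-\mu)\psi^2\big)\Big)e^{-f}\dv ,
\end{equation}
where $\dot\varrho=\frac12\tr\dot g-\dot f$. The coefficient of $\dot\varrho$ equals $\frac12\Delta_f\psi^2$.

\begin{lemma}\label{rigid}
Let $y$ be convex. A smooth variation that preserves $\int e^{-f}\dv$ and is killed by $dE_A$ for all $A\in\cA$ is trivial.
\end{lemma}

\begin{proof}
Fix $x\in M$. Consider those $A\in\R^d_+$ for which $A\cdot y$ has its only minimum at $x$, and has it nondegenerately. They form a nonempty open subset of the conormal space at $x$. For such an $A$, let $\psi$ be the ground state belonging to an element $\tau^2A+O(\tau)$ of $\cA$.

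By the harmonic approximation \cite{Simon}, after rescaling by $\sqrt\tau$ at $x$ the function $\psi$ converges in $H^1$ to the ground state of a harmonic oscillator. Thus, as measures,
\[
\psi^2e^{-f}\dv\to\delta_x,\qquad \tau^{-1}d\psi\otimes d\psi\,e^{-f}\dv\to\tfrac12\big(\tfrac12\mathrm{Hess}_x(A\cdot y)\big)^{1/2}\delta_x .
\]
Dividing \eqref{mudot} by $\tau^2$ gives $A\cdot\dot y(x)=0$. So $\dot y$ is tangent to $y(M)$, and we may assume $\dot y=0$.

Dividing by $\tau$ now shows that $\dot g(x)$ is orthogonal to the square root of $\mathrm{Hess}_x(A\cdot y)$. By freeness these square roots fill an open set. Hence $\dot g=0$. What remains of \eqref{mudot} gives $\Delta_f\dot\varrho=0$, and the constraint gives $\dot\varrho=0$.
\end{proof}

\begin{lemma}\label{heat}
Let $C$ be admissible, let $0<\alpha<\frac12$, and let $A_t\in\cA$ satisfy $tA_t=A+O(\sqrt t)$ with $A\in\R^d_+$. As $t\to0$, the gradient of $(2\pi)^nt^{n/2}\,\mathrm{Tr}\,C(tH_{A_t})$ converges in $C^\alpha$ to the gradient of $\int_M(IC)(A\cdot y)\dv$. The convergence is uniform for $z$ in a small $C^{2,\alpha}$-ball.
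\end{lemma}

\begin{proof}
We may take $C=e^{-ls}$. Let $k$ be the heat kernel of $tH_{A_t}$ at time $l$. By \eqref{mudot}, the gradient is a combination of the values on the diagonal of $k$, of $\nabla_x\nabla_{x'}k$, and of $\partial_lk$.

Rescale the metric by $1/t$ and use linear coordinates $u$ that are orthonormal at a given point $x$. The coefficients of the operator then differ from those of $-\Delta_{\R^n}+A\cdot y(x)$ by $O(\sqrt t\,(1+|u|))$, and their derivatives are $O(\sqrt t)$. Levi's parametrix and the interior Schauder estimates \cite{Friedman} show that the three quantities differ from their Euclidean values by $O(\sqrt t)$, and that their first derivatives are bounded. Mixed derivatives are reduced to derivatives in one variable by the semigroup property.

With the Euclidean values, the coefficient of $\dot\varrho$ cancels. What remains is
\[
(\pi/l)^{n/2}\int_Me^{-lA\cdot y}\big(\tfrac12\tr\dot g-lA\cdot\dot y\big)\dv ,
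\]
which is the claimed limit. In the original metric the error is $O(t^{1/2})$ in $C^0$ and $O(t^{-1/2})$ in $C^1$. By interpolation it is $O(t^{1/2-\alpha})$ in $C^\alpha$.
\end{proof}

\begin{proposition}\label{quantum}
There are a configuration $z=(g,f,y)$ with $g$ arbitrarily $C^2$-close to $g_0$, finitely many $A_a\in\cA$, simple eigenvalues $\mu_a$ of $H_{A_a}$, and numbers $c_a>0$, such that
\begin{enumerate}
\item $z$ is a critical point of $\cW-\sum c_a\mu_a$, and $\cL_z$ is injective;
\item a null vector of its Hessian that is killed by all $d\mu_a$ is trivial.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: existence.} Let $z_0$ and $P$ be given by Proposition \ref{classical}. Fix a small closed $C^{2,\alpha}$-ball about $z_0$ on which $y$ is convex. Apply Lemma \ref{heat} to each term of $P$ and fix a small $t$. Then multiply the derivative of each admissible function by a cutoff equal to $1$ on a very long interval. This changes the gradient arbitrarily little, by Weyl's bound and the polynomial bounds for the $C^2$-norms of eigenfunctions. We obtain a functional
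\[
\cS'=\cW+\sum_j\mathrm{Tr}\,C_j(H_{A_j}),
\]
with $C_j$ smooth, non-increasing, and zero for large arguments. The difference $e(z)=\nabla\cS'(z)-\nabla\cS_P(z)$ is as small in $C^\alpha$ on the ball as we like.

Each trace involves only finitely many eigenvalues. Its gradient is therefore a smooth map from $C^{l,\alpha}$ to $C^{l,\alpha}$ for every $l\geq2$. So these terms do not affect the Fredholm theory or the regularity theory of section 2.

Let $\Psi$ be the local inverse of the left side of \eqref{gauge} for $\cS_P$. The map $z\mapsto\Psi(-e(z))$ is compact and sends the ball into its interior. By Schauder's theorem its fixed points form a nonempty compact set $\mathcal Z$. They are smooth, and they are critical points of $\cS'$ by the proof of Lemma \ref{persist}.

\emph{Step 2: transversality.} For a finite set $\cB\subset\cA$, consider the following condition on a critical point.
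\begin{itemize}
\item[(T)] The functionals $dE_A$, $A\in\cB$, have no common nonzero null vector in $\mathcal N$.
\end{itemize}
It says that the $dE_A$ span the cokernel of the linearization of \eqref{gauge}, so it is an open condition. By Lemma \ref{rigid} and compactness, one set $\cB$ works at every point of $\mathcal Z$.

Replace $\cS'$ by $\cS'-\sum_{A\in\cB}b_AE_A$, with very small $b_A>0$. Schauder's theorem still gives a critical point. By compactness it is close to $\mathcal Z$, so it satisfies (T).

\emph{Step 3: simple eigenvalues.} Choose $\Lambda$ beyond the supports of the $C_j$ and outside the spectra of the $H_{A_j}$. Suppose some $H_{A_j}$ has a multiple eigenvalue below $\Lambda$, with orthonormal eigenfunctions $\psi_1,\psi_2$. Let $\sigma$ be the linear functional on variations obtained by polarizing \eqref{mudot} at $\psi_1,\psi_2$. It kills trivial variations. It is not zero, because $\psi_1\psi_2\not\equiv0$ by unique continuation. The eigenvalue splits along any curve with $\sigma(\dot z)\neq0$.

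We claim that $\sigma(\dot z)\neq0$ for some $\dot z$ such that $L\dot z$ lies in the span $\mathcal E$ of the $dE_A$, $A\in\cA$. Suppose not. Then $\sigma$ vanishes on $\mathcal N$, so $\sigma=Lv$ for a smooth $v$. If $\epsilon\in\mathcal E$ vanishes on $\mathcal N$, then $\epsilon=L\dot z$ for some $\dot z$, and $\epsilon(v)=\sigma(\dot z)=0$. Hence there is a $v_0\in\mathcal N$ with $\epsilon(v-v_0)=0$ for all $\epsilon\in\mathcal E$. By Lemma \ref{rigid}, $v-v_0$ is trivial. Thus $\sigma=0$, a contradiction.

By (T), the $\dot z$ in the claim are sums of variations that each involve $\cB$ and at most one further element $A'$. So we may assume that $\dot z$ involves only one. Add the term $-b_{A'}E_{A'}$ to the functional. By (T), the solutions $(z,b)$ of \eqref{gauge} form a manifold near our point, on which $b_{A'}$ is a submersion. We can therefore move in a direction with $\dot b_{A'}>0$ and $\sigma(\dot z)\neq0$.

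A small such move preserves (T) and the positivity of the coefficients. It increases the number of distinct eigenvalues below $\Lambda$. After finitely many moves, all these eigenvalues are simple.

Near the resulting point the functional has the form $\cW-\sum w_a(\mu_a)$, with $w_a'\geq0$. Put $c_a=w_a'(\mu_a)$. Where $c_a=0$ we also have $w_a''(\mu_a)=0$, and we discard these indices. Then (1) holds. The Hessian of $\cW-\sum c_a\mu_a$ differs from that of our functional by $\sum w_a''\,d\mu_a^2$, so (2) follows from (T).
\end{proof}

\section{Solutions with a single mass}

The eigenvalues found above are unrelated to each other. In this section we make them equal by adding a pair of spheres for each. We also pass to $\lambda>0$.

\begin{definition}
A critical point of \eqref{S} is \emph{good} if it is nondegenerate and the following hold.
\begin{enumerate}
\item $R$ is a sum of pairwise inequivalent absolutely irreducible representations, and some $\iota\in K$ acts on $R$ as $-1$.
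\item $\theta$ is not an eigenvalue of $-\Delta_f$ on $\iota$-invariant functions.
\item None of $\theta/2,\theta/4,\dots$ is an eigenvalue of $-\Delta_f$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{tune}
There is a good critical point with $\theta=2^{j}\lambda>0$, for some integer $j\geq1$, on a product of $M\times B$ with spheres of arbitrarily large dimension. The orbit space is $M$, and its metric is arbitrarily $C^2$-close to $g_0$.
\end{proposition}

\begin{proof}
Take the data of Proposition \ref{quantum}. Note that $\mu_a>0$. Let $\Sigma_0$ be the discrete set of all sums of an eigenvalue of $-\Delta_f$ on $M\times B$ and non-negative integer multiples of the $\mu_a$. Choose $\theta>2\max\mu_a$ so that
\begin{equation}\label{generic}
2^{-i}\theta\notin\Sigma_0\ \text{ for all } i\geq0,\qquad 2\sqrt{(\theta-\mu_a)^2+\mu_a^2}\notin\Sigma_0\ \text{ for all }a .
\end{equation}
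This excludes only countably many values. Let
\begin{align*}
X&=M\times B\times\prod_a\big(\Sph^{p_a}\times\Sph^{p_a'}\big),\\
K&=K_B\times\prod_a\big(O(p_a+1)\times O(p_a'+1)\big),\\
R&=\bigoplus_a\big(R_{A_a}\otimes\R^{p_a+1}\big)\oplus\big(\R^{p_a+1}\otimes\R^{p_a'+1}\big),
\end{align*}
and let $\iota$ be $-1$ in every $O(p_a+1)$. Then condition (1) holds.

Drop the index $a$. The invariant data consist of $z$ and four functions on $M$ for each $a$. These are the first eigenvalues $\eta,\eta'$ of the two spheres, and the amplitudes $\psi,Z$ of the two components of $\phi$. By \eqref{KK}, the integrand of \eqref{S} is that of $\cW$, plus terms of size $O(\lambda)$, plus the sum over $a$ of
\begin{multline*}
-\tfrac p4|d\log\eta|^2-\tfrac{p'}4|d\log\eta'|^2-|dZ|^2-|d\psi|^2+(p-1)\eta+(p'-1)\eta'\\
-\lambda p\log\eta-\lambda p'\log\eta'+(\theta-\eta-\eta')Z^2+(\theta-\eta-A\cdot y)\psi^2 .
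\end{multline*}
Take $\lambda=2^{-j}\theta$, $p=\lceil\kappa/\lambda\rceil$ and $p'=p+l$. The numbers $\kappa=\kappa_a>0$ and the integer $l\geq0$ will be fixed below. Make the change of variables
\[
\eta=(\theta-\nu)e^{-2v/\sqrt p},\qquad\eta'=\nu e^{-2v'/\sqrt p},\qquad Z=\sqrt{p-1}+Y ,
\]
where $\nu\in(0,\theta)$ is a real variable and $\int v'e^{-f}\dv=0$. As $j\to\infty$, the expression above converges smoothly, up to a constant, to
\begin{multline}\label{limit1}
-|d\psi|^2+(\nu-A\cdot y)\psi^2-w(\nu)\\
-|dv|^2-|dv'|^2-|dY|^2+4\big((\theta-\nu)v+\nu v'\big)Y .
\end{multline}
Here $w(\nu)=\kappa\log(\nu(\theta-\nu))-l\nu$. Thus $w'=\kappa u-l$, where $u(\nu)=\frac1\nu-\frac1{\theta-\nu}$. Since $u(\mu_a)>0$, we can set $\kappa_a=(c_a+l)/u(\mu_a)$, and then $w_a'(\mu_a)=c_a$.

The limit functional now has the following critical point. The configuration $z$ is the given one, $\nu_a=\mu_a$, the function $\psi_a$ is the eigenfunction with $\|\psi_a\|^2=c_a$, and $v=v'=Y=0$. We check that it is nondegenerate for a suitable $l$.

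The variables $(v,v',Y)$ decouple in the Hessian. On functions of mean zero their operator is $\Delta_f$ plus a constant matrix, whose eigenvalues are $0$ and $\pm2\sqrt{(\theta-\mu_a)^2+\mu_a^2}$. It is invertible by \eqref{generic}. On constants we have $v'=0$, and the form $4(\theta-\mu_a)vY$ is nondegenerate.

The Hessian in $(\psi_a,\nu_a)$ is nondegenerate, because $\mu_a$ is simple and $c_a>0$. Eliminating these variables leaves $\cW-\sum w_a(\mu_a)$. Its Hessian is that of $\cW-\sum c_a\mu_a$ plus
\[
\sum_a(c_a+l)\,\frac{-u'(\mu_a)}{u(\mu_a)}\,d\mu_a^2 ,
\]
and $-u'/u>0$ at $\mu_a$. By Proposition \ref{quantum}(2) and Lemma \ref{pencil}, it is nondegenerate for all but finitely many $l$. Fix such an $l$. Lemma \ref{persist} gives nondegenerate critical points of \eqref{S} for large $j$.

It remains to check the spectrum. Separate variables, using harmonics of degree $i_a$ on $\Sph^{p_a}$. In any bounded range the eigenvalues converge, with multiplicity, to numbers in $\Sigma_0+\sum i_a(\theta-\mu_a)$. We have $\theta-\mu_a>\theta/2$, and $\sum i_a$ is even for $\iota$-invariant functions. So (2) and (3) follow from \eqref{generic}. Only finitely many of the numbers $2^{-i}\theta$ need checking, since the first positive eigenvalue stays bounded away from zero.
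\end{proof}

\section{Proof of Theorem \ref{geom}}

We now remove the scalar field by adding Stiefel manifolds. Let $V_l(\R^p)$ be the space of $p\times l$ matrices with orthonormal columns.

\begin{proposition}\label{halve}
Suppose $(X,K,R)$ carries a good critical point with $\theta\geq2\lambda>0$, and $b_1(X)=0$. Let $l=\dim R+1$, let $p$ be large, and put $X'=X\times V_l(\R^p)$.
\begin{enumerate}
\item If $\theta>2\lambda$, then $X'$ carries a good critical point with the same $\lambda$ and with mass $\theta/2$.
\item If $\theta=2\lambda$, then $X'$ carries an Einstein metric with Einstein constant $\lambda$.
\end{enumerate}
In both cases the solution is invariant under $K'=K\times O(p)$. The metric on $X'/O(p)=X$ converges to the given one as $p\to\infty$.
\end{proposition}

\begin{proof}
Identify $\R^l$ with $R\oplus\R$. The group $O(p)$ acts on the Stiefel manifold from the left, and $K$ acts on it from the right. In case (1) let $R'=\R^p\otimes\R^l$, with mass $\theta/2$. In case (2) let $R'=0$.

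Put $r=p-l$. The isotropy representation of $O(r)$ is $\mathfrak{so}(l)\oplus(\R^l\otimes\R^r)$. An invariant metric is therefore given by an inner product $h_0$ on $\mathfrak{so}(l)$ and an inner product $h_1$ on $\R^l$. We regard both as matrices, with the elementary skew matrices as the reference orthonormal basis of $\mathfrak{so}(l)$. The formula for the scalar curvature of a homogeneous space \cite[7.39]{Besse} gives
\begin{multline*}
\scal(h)=r(p-2)\tr h_1^{-1}-\tfrac r2\,\tr(h_0\,\Lambda^2h_1^{-1})\\
-\tfrac r4\sum_\xi\big|h_1^{-1/2}[\xi,h_1]h_1^{-1/2}\big|^2+\scal(SO(l),h_0).
\end{multline*}
Here $\xi$ runs through an $h_0$-orthonormal basis. The invariant vector fields form $\mathfrak{so}(l)$, so the connection is an $\mathfrak{so}(l)$-valued one-form $\omega$ on $X$.

An $O(p)$-equivariant map to $R'$ has the form $\Phi(x,v)=vZ(x)$, where $Z$ is an $l\times l$ matrix. For it we have $|\Phi|^2=|Z|^2$ and
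\[
|d\Phi|^2=|DZ|^2+r\,\tr(Z^Th_1^{-1}Z)+\sum_\xi|\xi Z|^2 .
\]
Invariance under $K'$ means that $h_0,h_1,\omega$ and $Z$ are $K$-equivariant.

Put $\varepsilon=r^{-1/2}$ and $\zeta=(1-2\lambda/\theta)^{1/2}$, and substitute
\[
h_1=\frac{2r}\theta e^{2\varepsilon U},\qquad h_0=r\chi,\qquad\omega=\varepsilon a,\qquad Z=\varepsilon^{-1}\zeta\,\mathrm{Id}+Y .
\]
In case (2), $\zeta=0$ and $Y$ is absent. The only terms of the integrand that are not visibly regular at $\varepsilon=0$ are, up to a constant,
\[
\varepsilon^{-2}\Big[\tfrac\theta2\tr e^{-2\varepsilon U}+2\lambda\varepsilon\,\tr U+\tfrac\theta2\tr\big((\zeta+\varepsilon Y)^T(1-e^{-2\varepsilon U})(\zeta+\varepsilon Y)\big)\Big].
\]
The coefficient of $\varepsilon^{-1}$ is $(-\theta+2\lambda+\theta\zeta^2)\tr U=0$. So, after subtracting a constant, the integrand is smooth at $\varepsilon=0$. Let $Y_s$ and $Y_a$ be the symmetric and skew parts of $Y$. The limit is $\scal+|\nabla f|^2+2\lambda f$ plus the sum of
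\begin{align}
&-|dU|^2-|dY_s|^2+2\lambda|U|^2+2\theta\zeta\langle U,Y_s\rangle,\label{b1}\\
&-\tfrac14|d\chi|_\chi^2-\tfrac{\theta^2}8\tr\chi-2\zeta^2\tr\chi^{-1}+\lambda\log\det\chi,\label{b2}\\
&-\tfrac14|da|_\chi^2-|dY_a+\zeta a|^2 .\label{b3}
\end{align}
The $K'$-invariant vector fields on $X'$ are the invariant vector fields on $X$, together with the equivariant maps $\varepsilon\xi:X\to\mathfrak{so}(l)$. The action of $\xi$ is also smooth in $\varepsilon$. Its limit is $\dot a=d\xi$, $\dot Y_a=-\zeta\xi$.

We now exhibit a nondegenerate critical point of the limit. In case (1), the matrix of the potential in \eqref{b1} is
\[
\begin{pmatrix}2\lambda&\theta\zeta\\ \theta\zeta&0\end{pmatrix}.
\]
Its eigenvalues are $\theta$ and $2\lambda-\theta<0$. An orthogonal change of variables turns \eqref{b1} into two free fields $U_+$ and $U_-$ with these masses. In case (2) there is only $U_+=U$, of mass $2\lambda=\theta$.

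The field $U_+$ takes values in $\mathrm{Sym}^2\R^l=R\oplus(\mathrm{Sym}^2R\oplus\R)$. Let its $R$-component be the given $\phi$, and keep the given $g$ and $f$. Set $\chi=\frac4\theta\mathrm{Id}$, which is the critical point of the potential in \eqref{b2}. Set all other fields equal to zero.

This is a critical point. Its Hessian is the direct sum of the given nondegenerate Hessian and four further blocks.
\begin{itemize}
\item The remaining components of $U_+$ are $\iota$-invariant functions. The operator $\Delta_f+\theta$ is invertible on them by goodness.
\item The block of $U_-$ is negative definite.
\item The block of $\chi$ is negative definite, since the potential in \eqref{b2} has negative second derivative along the curves $\frac4\theta e^{tS}$.
\item The null vectors of \eqref{b3} are trivial. If $\zeta>0$ this is clear, and $\xi$ acts injectively. If $\zeta=0$ it follows from $b_1(X)=0$. In that case $\xi$ acts injectively because condition (1) of goodness implies that $K$ fixes no nonzero element of $\mathfrak{so}(l)$.
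\end{itemize}
Lemma \ref{persist} now gives a nondegenerate critical point on $X'$ for large $p$. Its weighted Laplacian on $O(p)$-invariant functions converges to the given one on $X$.

In case (2) the weight $f'$ on $X'$ is $K'$-invariant and satisfies \eqref{feq}. For large $p$, the number $2\lambda=\theta$ is not an eigenvalue on $K'$-invariant functions, by condition (2) of goodness. So $f'$ is constant and the metric is Einstein.

In case (1) it remains to verify goodness. Condition (1) holds with $\iota'=-1\in O(p)$. The representations of $O(p)$ in $L^2(V_l(\R^p))$ have highest weights $k_1\geq\dots\geq k_l\geq0$. The element $\iota'$ acts on them by $(-1)^{|k|}$, where $|k|=\sum k_i$.

For $h_1=\mathrm{Id}$, the Laplacian in the directions $\R^l\otimes\R^r$ is the difference of the Casimir operators of $\mathfrak{so}(p)$ and $\mathfrak{so}(l)$. The first is at least $\sum k_i^2+(p-2l)|k|$. The second is at most $\sum k_i^2+l|k|$. Hence the eigenvalues of $X'$ of type $k$ are at least $\frac\theta2|k|(1-o(1))$, uniformly in $k$.

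For large $p$ they exceed $\theta/4$ if $|k|\geq1$, and they exceed $\theta/2$ if $|k|\geq2$. The eigenvalues with $k=0$ converge to those of $X$, which avoid $\theta/2,\theta/4,\dots$. This proves conditions (2) and (3) for the mass $\theta/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
Start with the critical point of Proposition \ref{tune}, which has $\theta=2^j\lambda$. All the manifolds involved have $b_1=0$, since $\pi_1(M)$ is finite. Apply Proposition \ref{halve}(1) $j-1$ times, and then apply Proposition \ref{halve}(2).

We obtain an Einstein metric with constant $\lambda>0$ on $M\times F$. Here $F$ is the product of $B$, some spheres and $j$ Stiefel manifolds. The group acts transitively on $F$ and trivially on $M$. The manifold $B$ is $2q$-connected, and the other factors are as highly connected as we like. At each step the metric on the orbit space $M$ changed arbitrarily little.
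\end{proof}

\appendix
\section{Products with positive Ricci curvature}

In this appendix, which is independent of the rest of the paper, we prove the statement needed to pass from Theorem \ref{geom} to Theorem \ref{main}.

\begin{proposition}\label{stable}
If $M$ is closed and $\pi_1(M)$ is finite, then $M\times\Sph^l$ admits a metric with $\Ric>0$ for all large $l$.
\end{proposition}

Call a compact manifold \emph{positive} if it carries $(g,f)$ with $\Ric_f^2>0$ and strictly convex, possibly empty, boundary. We show that positivity survives the removal of a submanifold of codimension at least three. The local model is a perturbation of the static solution of \cite{JNW}.

\begin{lemma}\label{model}
Let $q\geq3$, $p\geq0$ and $\beta=(q-2)/2$. On a region $\{|x|\geq s_0\}\subset\R^p\times\R^q$ there are a metric $e^{2a}dy^2+e^{2b}dx^2$ and a weight $c$ with the following properties. The functions $a,b,c$ depend only on $|x|$, and their $i$-th derivatives are $O(|x|^{-\beta-i})$. The boundary is strictly convex. Finally, $\Ric^2_c\geq\kappa|x|^{-\beta-2}$ for some $\kappa>0$.
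\end{lemma}

\begin{proof}
Let $k=q-2$ and $u=|x|^{-k}$. On $|x|>1$ put $\hat g=(1-u^2)^{2/k}dx^2$ and $\sigma=\log\frac{1+u}{1-u}$. A direct calculation gives $\hat\Delta\sigma=0$ and $\Ric(\hat g)=\frac{k+1}kd\sigma^2$.

Consider the metric $e^{2a}dy^2+e^{2\varphi}\hat g$ with weight $c=k\varphi+pa$. Then
\[
\Ric_c^2=-e^{2a-2\varphi}(\hat\Delta a)\,dy^2-(\hat\Delta\varphi)\,\hat g+\tfrac{k+1}kd\sigma^2-k\,d\varphi^2-p\,da^2-\tfrac12dc^2 .
\]
Take $a=\delta\sqrt\sigma$ and $\varphi=\frac\alpha k\sigma+\delta\sqrt\sigma$, where $1<\alpha^2<\frac43$.

For $\delta=0$, the radius of the spheres $|x|=\text{const}$ tends to infinity as $|x|\to1$, because $\alpha>1$. Choose $s_0$ at which this radius has negative derivative. Since also $a'<0$, the boundary is strictly convex for small $\delta>0$.

We have $\frac{k+1}k-\frac{\alpha^2}k-\frac{\alpha^2}2>0$. So the last four terms of $\Ric^2_c$ add up to at least $-C\delta^2\sigma^{-1}d\sigma^2$. The first two are multiples of $-\delta\hat\Delta\sqrt\sigma=\frac\delta4\sigma^{-3/2}|d\sigma|^2$, which is comparable to $\delta|x|^{-\beta-2}$. They dominate for small $\delta$.
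\end{proof}

\begin{lemma}\label{remove}
Let $Y$ be positive. Let $D\subset Y$ be a compact submanifold of codimension $q\geq3$, transverse to $\partial Y$, with $\partial D=D\cap\partial Y$. Then the complement of a tubular neighborhood of $D$ is positive.
\end{lemma}

\begin{proof}
After an isotopy, $D$ meets $\partial Y$ orthogonally. Extend both slightly past the boundary. Let $r$ be the distance to $D$, and put $\eta=(\varepsilon/r)^\beta$. Let $\Pi$ be a field of orthogonal projections near $D$ that extends the projection to the normal bundle. On $\{s_0\varepsilon\leq r\leq r_0\}$ set
\[
\tilde g=e^{2a}g((1-\Pi)\cdot,\cdot)+e^{2b}g(\Pi\cdot,\cdot),\qquad\tilde f=f+c,
\]
where $a,b,c$ are evaluated at $r/\varepsilon$.

At a point at distance $r$ from $D$, use Fermi coordinates centered at the nearest point of $D$, and rescale by $1/r$. The tensor $\Ric^2_{\tilde f}$ is then a fixed smooth function $\Psi(J,J')$. Here $J$ is the $2$-jet of $(g,\Pi,f)$ and $J'$ is the $2$-jet of $(a,b,c)$. We have $J=J_0+O(r)$, where $J_0$ is the Euclidean jet, and $J'=O(\eta)$. Since $\Psi(J_0,0)=0$,
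\[
\Psi(J,J')=\Psi(J,0)+\Psi(J_0,J')+O(r\eta).
\]
Scaling back, we find
\[
\Ric^2_{\tilde f}(\tilde g)\geq\Ric_f^2(g)+(\kappa' \eta r^{-2}-C\eta r^{-1})g,
\]
with $\kappa'>0$ and $C$ independent of $\varepsilon$ and $r_0$.

The same argument applies to the second fundamental form of $\partial Y$. By orthogonality, the rescaled boundary is within $O(r)$ of a hyperplane $\{y_1=\text{const}\}$. Such hyperplanes are totally geodesic in the model. So the second fundamental form of $\partial Y$ changes by $O(\eta)$.

To compensate, multiply $\tilde g$ by $e^{2\omega}$, where $\omega=C_1\eta\zeta$. Here $\zeta$ vanishes on $\partial Y$, has outward derivative $1$ there, and satisfies $|\zeta|\leq\delta$. For large $C_1$ this restores the strict convexity of $\partial Y$. The rescaled $2$-jet of $\omega$ is $O(C_1\eta(\delta+C_\zeta r))$. Choose $\delta$ small, and then $r_0$ small. Then $\Ric^2_{\tilde f}$ stays positive, and $\{r=s_0\varepsilon\}$ is strictly convex as in the model.

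Now cut off $a,b,c,\omega$ on $r_0/2\leq r\leq r_0$. In this region they are $O(\varepsilon^\beta)$ in $C^2$, so all the inequalities survive for small $\varepsilon$. The two strictly convex faces of the boundary meet transversally. We round the corner by taking a regularized maximum of strictly convex defining functions.
\end{proof}

\begin{lemma}\label{close}
Let $Y$ be positive with nonempty boundary, and let $V\to Y$ be a vector bundle of rank $m+1\geq3$. Then the boundary of the disc bundle of $V$ admits a metric with $\Ric>0$.
\end{lemma}

\begin{proof}
We have $\Ric^m_f\geq\Ric^2_f>0$. Put $w=e^{-f/m}$. Let $\rho\leq0$ be a defining function for $\partial Y$ that is strictly convex near $\partial Y$. Let $h=\chi(-\rho)$, where $\chi(0)=0$ and $\chi'(s)$ is $1/(2\sqrt s)$ times a non-increasing cutoff equal to $1$ near $0$. Then $-\chi''\geq\chi'/(2s)$. If the cutoff has small support, then on the interior of $Y$
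\[
\Ric-m\frac{\Hess(wh)}{wh}=\Ric^m_f+\frac1h\big(m\chi'\,\Hess\rho-m\chi''d\rho^2-\chi'(df\otimes d\rho+d\rho\otimes df)\big)>0 .
\]
Choose a bundle metric $g_V$ and a metric connection, and give $V$ the metric $g+w^2g_V$. The hypersurface $E=\{|v|=\delta h\}$ is smooth and is diffeomorphic to the boundary of the disc bundle. We claim that it has $\Ric>0$ for small $\delta$.

Near $\partial Y$ it is the zero set of $\Phi=\delta^{-2}|v|^2+\rho$. The Hessian of $|v|^2$ equals $2g_V$ on vertical vectors and vanishes on horizontal ones, and its mixed terms are $O(|v|)$. Hence there is an $h_1>0$ such that, for small $\delta$, on $E\cap\{h\leq h_1\}$ we have
\[
\Hess\Phi(Z,Z)\geq c\big(\delta^{-2}|Z^{\rm vert}|^2+|Z^{\rm hor}|^2\big),\qquad|\nabla\Phi|\leq C(1+h/\delta).
\]
The tangent space of $E$ contains an $m$-dimensional vertical subspace. So all principal curvatures are at least $c'/(1+h/\delta)$, and at least two of them are at least $c'\delta^{-2}/(1+h/\delta)$. The Gauss equation gives $\Ric\geq c'^2(\delta+h)^{-2}-C$. This is positive when $h_1$ and $\delta$ are small.

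Over $\{h\geq h_1\}$, $E$ is a sphere bundle with a connection metric. Its fibers have radius $\delta wh$ and its base metric is $g+O(\delta^2)$. By O'Neill's formulas \cite[9.36]{Besse}, as $\delta\to0$ the horizontal Ricci curvature converges to $\Ric-m\Hess(wh)/(wh)$. The vertical Ricci curvature tends to $+\infty$, and the mixed terms stay bounded. This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stable}]
Let $n=\dim M$, embed $\Gamma=\pi_1(M)$ in some $U(k)$ with $k\geq1$, and take $j\geq\max(n,3)$. The complex Stiefel manifold $U(k+j)/U(j)$ is $2j$-connected. Its normal homogeneous metric has $\Ric>0$, and $\Gamma$ acts freely and isometrically from the right. The quotient $Y$ is positive and has dimension $N\geq\max(2n+1,7)$.

By obstruction theory and general position, there is an embedding $M\subset Y$ inducing an isomorphism on $\pi_1$. Let $\nu$ be its normal bundle, $U$ a closed tubular neighborhood, and $Y'=Y\setminus\mathrm{int}\,U$. The codimension is at least three, so $\partial U$, $U$, $Y'$ and $Y$ have the same fundamental group. Since $\pi_2(Y)=0$, the pair $(Y,U)$ is $2$-connected. Excision in the universal cover shows that $(Y',\partial U)$ is $2$-connected too.

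Wall's theorem \cite{Wall} says that a cobordism of dimension $N$ that is $i$-connected relative to one end, with $i\leq N-4$, has a handle decomposition on that end with no handles of index $\leq i$. So $Y$ is obtained from $U$ by attaching handles of index at least three. Removing such a handle amounts to removing a tubular neighborhood of its cocore, which has codimension at least three. By repeated use of Lemma \ref{remove}, $U$ is positive.

For large $l$ there is a bundle $\nu'$ over $M$, of rank at least three, such that $\nu\oplus\nu'$ is trivial of rank $l+1$. Apply Lemma \ref{close} to the pullback of $\nu'$ to $U$. The boundary of its disc bundle is $M\times\Sph^l$.
\end{proof}

\end{document}
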